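# Global well-posedness and scattering for the cubic nonlinear Schrödinger equation with large localized random data, down to the $\Phi^4_3$ field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the defocusing cubic Schrödinger equation on $\mathbb R^d$, $d\in\{3,4\}$, with spatially localized Gaussian data of arbitrary size and without symmetry. Throughout the probabilistically subcritical range $S>-\frac12$ we prove that, almost surely, the solution is global and scatters. No renormalization is needed there. After Wick ordering, the same holds at the critical regularity $-\frac12$, and for a $\Phi^4_3$ field on $\mathbb R^3$ multiplied by any smooth compactly supported function. In pseudoconformal variables, the solution is an explicit multilinear expansion plus a remainder in a classical Sobolev space. The critical case rests on a cancellation which makes the linearized Duhamel operator almost nilpotent.

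## 1. Introduction

This paper concerns the defocusing cubic Schrödinger equation
$$(i\partial_t+\Delta)u=|u|^2u\quad\text{on }\mathbb R\times\mathbb R^d,\qquad u(0)=f,\qquad d\in\{3,4\}.\tag{1.1}$$
Its scaling-critical Sobolev exponent is $\frac{d-2}2$, and below this exponent it is ill-posed [CCT]. Casteras, Földes and Uraltsev [CFU] proved almost sure local well-posedness for the Wiener randomization of $f\in H^S$, with $S>0$ if $d=3$ and $S>\frac14$ if $d=4$. They also proved scattering for small data. They point to three problems beyond their method:

- the global behavior of large solutions;
- the range between $S=0$ and the probabilistic scaling exponent $-\frac12$ of [DNY], and the role of renormalization on $\mathbb R^d$;
- data coming from constructive quantum field theory, such as $\Phi^4_3$.

We solve all three for spatially localized data.

Let $\xi$ be a white noise on $\mathbb R^d$ with values in a real separable Hilbert space $\mathsf K$. Let $\mathcal A^\alpha$ be the space of measurable symbols $a:\mathbb R^d\times\mathbb R^d\to\mathsf K\otimes\mathbb C$ such that
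$$|\partial_x^\nu a(x,k)|\lesssim_{\nu,M}\langle x\rangle^{-M}\langle k\rangle^{-\alpha}\quad\text{for all }\nu,M.$$
No smoothness in $k$ is required. For $a\in\mathcal A^{\alpha_0}$ put
$$\mathfrak f=a(x,D)\xi,\qquad \mathfrak f_N=a(x,D)\theta_N(D)\xi,\qquad N\in2^{\mathbb N}.\tag{1.2}$$
Here $0\le\theta_N\le1$, $\theta_N=1$ for $|k|\le N$, and $\theta_N=0$ for $|k|\ge CN$. Almost surely, $\mathfrak f_N$ is a Schwartz function and $\mathfrak f\in H^S$ for all $S<\alpha_0-\frac d2$.

The probabilistic scaling corresponds to $\alpha_0=\frac{d-1}2$. At this value $\mathbb E|e^{it\Delta}\mathfrak f|^2$ is typically of size $1/|t|$, which is not integrable. We then use the Wick-ordered equation
$$(i\partial_t+\Delta)u=|u|^2u-2\big(\mathbb E|z_N|^2\big)u-\big(\mathbb Ez_N^2\big)\bar u,\qquad z_N=e^{it\Delta}\mathfrak f_N.\tag{1.3}$$
The last term vanishes for circularly symmetric data.

**Theorem 1.1 (Global well-posedness and scattering).** *Let $d\in\{3,4\}$, $\frac{d-1}2\le\alpha_0<\frac d2$ and $a\in\mathcal A^{\alpha_0}$. Let $u_N$ be the classical solution with datum $\mathfrak f_N$ of (1.1) if $\alpha_0>\frac{d-1}2$, and of (1.3) if $\alpha_0=\frac{d-1}2$. Almost surely, the following hold for every $S<\alpha_0-\frac d2$.*

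1. ***Convergence.*** *Each $u_N$ is global, and $u_N$ converges in $L^\infty(\mathbb R;H^S)$ to a function $u\in C(\mathbb R;H^S)$ with $u(0)=\mathfrak f$. The limit does not depend on the cutoffs $\theta_N$.*
2. ***Regularity.*** *For $t\ne0$, $u$ is smooth and solves (1.1), respectively (1.3) with $e^{it\Delta}\mathfrak f$ in place of $z_N$. Moreover $\|u(t)\|_{L^\infty}\lesssim|t|^{-d/2}$ for $|t|\ge1$.*
3. ***Scattering.*** *There are $u_\pm\in H^S$ such that, for every $m$,*
$$\big\|\langle x\rangle^m\big(e^{-it\Delta}u(t)-u_\pm\big)\big\|_{L^2}\lesssim|t|^{1-d}\qquad\text{as }t\to\pm\infty.$$

*The implicit constants are random.*

To state the second result, let $d=3$. Let $X$ and $\Theta$ be the values at $\tau=0$ of the stationary solutions of
$$(\partial_\tau+1-\Delta)X=\sqrt2\,\xi,\qquad(\partial_\tau+1-\Delta)\Theta={:}|X|^2X{:},$$
where $\xi$ is real or complex space-time white noise. Thus $X$ is the massive Gaussian free field. Consider random fields that admit a coupling
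$$\phi=X-\lambda\Theta+\zeta,\qquad\langle x\rangle^{-C}\zeta\in H^{1-\epsilon}\ \text{ a.s., for every }\epsilon>0\text{ and some }C=C(\epsilon).\tag{1.4}$$
No independence between $\zeta$ and $X$ is assumed. Gubinelli and Hofmanová [GH, Section 4] proved that the $\Phi^4_3$ measures on $\mathbb R^3$ obtained as limits of lattice measures admit such a coupling, for every $\lambda>0$. The value of the Gaussian mass plays no role below.

**Theorem 1.2 ($\Phi^4_3$ data).** *Let $\phi$ satisfy (1.4), let $\chi\in C_c^\infty(\mathbb R^3)$, and let $\theta_N=\theta(\cdot/N)$ with $\theta$ smooth. Let $u_N$ solve (1.3) with $u_N(0)=\chi\,\theta_N(D)\phi$ and $z_N=e^{it\Delta}(\chi\,\theta_N(D)X)$. Then the conclusions of Theorem 1.1 hold almost surely, for every $S<-\frac12$, with $u(0)=\chi\phi$.*

Spatial localization is essential to the proof. In particular, Theorem 1.1 does not contain the local theorem of [CFU]. Also, the law of $\chi\phi$ is not invariant, so Theorem 1.2 does not address the invariance of the $\Phi^4_3$ measure.

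### 1.1. The unit-scale Wiener randomization

Let $Q_j$, $j\in\mathbb Z^d$, be smooth unit-scale frequency projections that sum to the identity. Let $g_j$ be independent standard complex Gaussians. Suppose that
$$\|\langle x\rangle^mQ_jf\|_{L^2}\lesssim_m\langle j\rangle^{-\alpha_0}\quad\text{for all }m.$$
This holds, for instance, for every compactly supported $f$ with $|\hat f(k)|\lesssim\langle k\rangle^{-\alpha_0}$.

The Wiener randomization $\sum_jg_jQ_jf$ then has the form (1.2). Indeed, take complex noise, and let $a(x,k)$ be a fixed multiple of $e^{-ik\cdot x}Q_jf(x)$ for $k\in j+[0,1)^d$. Another example of (1.2) is $\chi\langle D\rangle^{-\alpha_0}\xi$. For $d=3$ and $\alpha_0=1$, this is the localized free field.

### 1.2. Motivation and history

**NLS on the torus.** Bourgain [B96] constructed Gibbs dynamics on $\mathbb T^2$. Deng, Nahmod and Yue [DNY] proved local well-posedness in the full probabilistically subcritical range. The $\Phi^4_3$ measure is critical for the cubic Schrödinger equation. For the wave equation it is subcritical, and it was treated in [BDNY].

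**NLS on Euclidean space.** The local theory for Wiener randomized data goes back to [BOP]. Large-data scattering with this randomization was proved for radial $f$ of positive regularity, in [KMV, DLM] for $d=4$ and in [Ca, SSW1] for $d=3$. The works [Sp, SSW2] remove radial symmetry by using finer randomizations. In [SSW2] the regularity is arbitrary, but the frequency cubes shrink accordingly. The paper [OOPT] shows that a Sobolev condition alone does not control the Picard iterates below $L^2$. Deterministic scattering in $H^S(\mathbb R^3)$, $S>\frac12$, is proved in [SZ].

The use of the pseudoconformal symmetry for localized rough data is classical [B99]. For random data it appears, as the lens transform, in [BTT, De, PRT, BTh, La]. These works stay near or above $L^2$, and rely on an invariant or quasi-invariant measure or on smallness. We use neither.

### 1.3. Outline of the paper

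The pseudoconformal transform turns $\mathfrak f$ into a smooth function that decays slowly in space, and sends $t=0$ to $s=\infty$. Following the philosophy of [CFU], we subtract a high-order Picard iterate and solve for a remainder deterministically. Once a neighborhood of $s=\infty$ has been crossed, an energy estimate in the spirit of [BT, DSS] reaches $s=0$, that is, $t=\infty$.

We do not expand the iterates into trees. We estimate them pointwise from $L^2$ bounds on their derivatives with respect to the noise, together with translation covariance. Related uses of the Gaussian Poincaré inequality appear in [LOTT].

At critical regularity the linearized Duhamel operator is not small. We show that its only large part multiplies the free wave by a real, slowly varying potential. To leading order this changes the phase and not the density, so the cube of the operator is small. This is reminiscent of the cancellation of irregular chains in [DH].

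Finally, we treat $\zeta$ in (1.4) as a Cameron–Martin shift of an auxiliary noise, an idea familiar from rough paths [FH].

**Organization of the paper.** Section 2 treats the free evolution and Section 3 the linearized equation. Section 4 contains two multilinear estimates. Section 5 proves a deterministic theorem, and Section 6 verifies its hypotheses. Section 7 concludes.

### 1.4. Notation

- $L,N,Q,\sigma\in\{1,2,4,\dots\}$ and $I_\sigma=[\sigma,2\sigma]$. The integer $m\ge10$ is arbitrary, and $\nu$ is a multi-index.
- Fix $\alpha<\alpha_0$ close to $\alpha_0$, and put $\beta=d-1-2\alpha$ and $\kappa=\alpha_0-\alpha$.
- In the *subcritical case* $\alpha_0>\frac{d-1}2$, we take $\beta<0$, $0<\delta\ll|\beta|$ and $g=|\beta|/2$.
- In the *critical case* $\alpha_0=\frac{d-1}2$, we take $0<\beta\ll\delta\ll1$ and $g=\frac1{100}$.
- In both cases $\epsilon=|\beta|/10$ and $\alpha'=\alpha-4\delta$. Note that $\alpha'>\frac d4$, and that $\alpha'$ can be taken arbitrarily close to $\alpha_0$.
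- $\mathsf H=L^2(\mathbb R^d;\mathsf K)$. The subspace $\mathsf H_L$ consists of the functions with Fourier support in $L/2<|k|\le L$, or in $|k|\le1$ if $L=1$. We write $\partial_h$ for the derivative in $\xi$ in the direction $h$.

Sections 2, 4 and 6 concern the data
$$f=a(x,D)\xi+\chi\,\theta(D)\Theta,\qquad\pi=(a,\chi,\theta).\tag{1.5}$$
Here $a\in\mathcal A^\alpha$, $\chi$ is Schwartz, and $\theta$ is a standard symbol of order $\kappa$. We take $\chi=0$ except in the critical case with $d=3$. In that case $\mathsf K$ contains the $L^2$ space of the variable $\tau<0$, so that $X$ and $\Theta$ are functions of $\xi$.

Both $a$ and $\theta$ have compact support in $k$, so $f$ is Schwartz. **All bounds are uniform over bounded sets of $\pi$, and independent of these supports.**

For a family of random variables, $A_\iota\prec B_\iota$ means that $\sup_\iota A_\iota/B_\iota$ has all moments bounded in this uniform way. We use two standard facts without further comment:

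- All moments of a Hilbert-valued Gaussian polynomial of fixed degree are comparable.
- Pointwise bounds on all moments, with polynomial bounds on the derivatives in the parameters, imply $\prec$ at the cost of an arbitrarily small power of the parameters. This follows from Morrey's inequality on small cubes.

## 2. The linear evolution

For $t>0$ set $s=1/t$, $y=x/t$, and
$$u(t,x)=t^{-d/2}e^{i|x|^2/4t}\,\overline{U(s,y)}.\tag{2.1}$$
Then $e^{-is\Delta}U(s)=\mathcal Te^{-it\Delta}u(t)$, where $\widehat{\mathcal Tf}(\eta)=c_d\overline{f(2\eta)}$. The map $\mathcal T$ is antiunitary, and
$$\|\langle y\rangle^S\mathcal Tf\|_{H^m}\approx\|\langle x\rangle^mf\|_{H^S}.$$

Write $F=\mathcal Tf=F_1+F_3$ according to (1.5), and put $Z=e^{is\Delta}F_1$. The equation becomes
$$(i\partial_s+\Delta)U=\mathcal N(U):=s^{d-2}\big(|U|^2U-2\rho U-\tilde\rho\bar U\big).\tag{2.2}$$
Here $\rho=\mathbb E|Z|^2$ and $\tilde\rho=\mathbb EZ^2$ in the critical case, and $\rho=\tilde\rho=0$ in the subcritical case.

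For $s\ge1$ we use the norms
$$|w|_s=\sum_{|\nu|\le m}\|\langle y/s\rangle^{-1}\partial^\nu w\|_{L^2},\qquad\|U\|_*=\sum_{|\nu|\le m}\|\langle y/s\rangle^{1/2}\partial^\nu U\|_{L^\infty},$$
$$[U]_\sigma^2=\int_{I_\sigma}s^{d-2}\|U(s)\|_*^2\,ds.$$

**Lemma 2.1.** *If $\|\langle y/L\rangle^MG\|_{H^M}\le1$ with $M$ large depending on $\nu$, then for $\tau\ge0$*
$$|\partial^\nu e^{i\tau\Delta}G(y)|\lesssim\omega_L(\tau,y):=\min(1,L/\tau)^{d/2}\langle y/(L+\tau)\rangle^{-d}.$$
*Moreover, $\sum_LL^{-\gamma}\omega_L(\tau,y)\lesssim(\langle\tau\rangle+|y|)^{-\gamma}$ for $0<\gamma<\frac d2$.*

*Proof.* The first factor of $\omega_L$ comes from Sobolev embedding, the dispersive estimate, and $\|\partial^\nu G\|_{L^1}\lesssim L^{d/2}$. The second comes from $ye^{i\tau\Delta}=e^{i\tau\Delta}(y-2i\tau\nabla)$. The sum is geometric. ∎

Expand $a(\cdot,k)$ as a Fourier integral in $x$, and note that $\mathcal A^\alpha$ is stable under $x$ and $\partial_x$. This gives
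$$\|\langle y/L\rangle^M\partial_hF_1\|_{H^M}\lesssim L^{-\alpha}\|h\|,\qquad h\in\mathsf H_L.\tag{2.3}$$
Hence the contribution of $\mathsf H_L$ to $\partial^\nu Z(s,y)$ has standard deviation $O(L^{-\alpha}\omega_L(s,y))$. Consequently
$$|\partial^\nu Z|\prec(\langle s\rangle+|y|)^{\epsilon-\alpha},\qquad|\partial^\nu\rho|+|\partial^\nu\tilde\rho|\lesssim(\langle s\rangle+|y|)^{-2\alpha}.\tag{2.4}$$
In particular, $[Z]_\sigma\prec\sigma^{\beta/2+\epsilon}$.

The rest of this section concerns the critical case. Fix $Q\le\sigma^{1/2}$, and let $\Pi$ be the Fourier projection onto $|\eta|\le Q/\sigma$. Let $Z^{\rm mid}$ be the contribution to $Z$ of the shells $\sigma Q^{-1/8}<L\le\sigma^2$. Since $\frac d2-\alpha\ge\frac12$, summing over the other shells gives
$$\sup_{s\in I_\sigma}\|Z-Z^{\rm mid}\|_{W^{m,\infty}}\prec\sigma^{\epsilon-\alpha}Q^{-1/16}.\tag{2.5}$$
Since $\alpha\le\frac32$, (2.3) also gives $Z^{\rm mid}=e^{is\Delta}A\xi$, where for every $M$
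$$\|A\|_{\mathsf H\to H^M}\lesssim\sigma^{-\alpha}Q^{3/16},\qquad\|A\|_{HS(\mathsf H,H^M)}\lesssim\sigma^C.\tag{2.6}$$

**Lemma 2.2.** *Let $Q\approx\sigma^{1/2}$ and $s\in I_\sigma$. Let $B$ be a deterministic operator with values in $L^2$, such that $\|B\|\lesssim1$ and $\|B\|_{HS}\lesssim\sigma^{d/8}$. Then all moments of $\|\Pi\,\overline{\partial^\nu Z(s)}\,B\|$ are $O(\sigma^{\epsilon-\alpha-1/32})$.*

*Proof.* By (2.5) it suffices to consider $Z^{\rm mid}$. For deterministic $\psi$, (2.6) bounds the variance of the Fourier transform of $\overline{\partial^\nu Z^{\rm mid}}\psi$ at each frequency by $C\sigma^{-2\alpha}Q^{3/8}\|\psi\|_{L^2}^2$. Therefore
$$\mathbb E\|\Pi\,\overline{\partial^\nu Z^{\rm mid}}B\|_{HS}^2\lesssim(Q/\sigma)^d\sigma^{-2\alpha}Q^{3/8}\sigma^{d/4}\lesssim\sigma^{-2\alpha-1/2}.\qquad∎$$

**Lemma 2.3.** *We have $\|F_3\|_{H^m}\prec1$ and $|\partial^\nu e^{i\tau\Delta}F_3|\prec(\langle\tau\rangle+|y|)^{-6/5}$. In particular, $[e^{is\Delta}F_3]_\sigma\prec\sigma^{-1/5}$. Moreover, all moments of*
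$$\Gamma_L:=\sup_{h\in\mathsf H_L,\ \|h\|\le1}\Big(\|\langle y\rangle^\delta\partial_hF_1\|_{H^m}+\|\langle y\rangle^\delta\partial_hF_3\|_{H^m}\Big)$$
*are $O(L^{3\delta-\alpha})$.*

*Proof.* The term $F_1$ is covered by (2.3), so we may assume $d=3$. The spectral density of $\Theta$ is at most
$$C\langle k\rangle^{-2}\int_{k_1+k_2+k_3=k}\Big(\sum_j\langle k_j\rangle^2\Big)^{-1}\prod_j\langle k_j\rangle^{-2}\lesssim\langle k\rangle^{-4}.$$
This gives the $H^m$ bound. It also shows that linear functionals of $\chi\theta(D)\Theta$ have the same variance as those of a Gaussian datum with symbol in $\mathcal A^{5/4}$. The pointwise bound then follows as (2.4) did.

For the derivative, consider the real case; the complex case is identical. We have
$$\partial_h\Theta=3\int_0^\infty e^{-\tau(1-\Delta)}\big({:}X^2{:}\,\partial_hX\big)(-\tau)\,d\tau.$$
Put $\delta'=\delta+\kappa$ and $e=\delta'/10$, and define $r$ by $2/r=1-\delta'-3e$. We combine the following standard facts.

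- At each time, $\langle x\rangle^{-1}{:}X^2{:}$ has all moments in $C^{-1-e}$.
- Multiplication maps $C^{-1-e}\times H^{1+2e}$ to $H^{-1-2e}$.
- With the weight $\langle x\rangle^{-1}$, the semigroup maps $H^{-1-2e}$ to $H^{\delta'}$ with norm $O(\tau^{-(1+2e+\delta')/2}\exp(-\tau/2))$. This function belongs to $L^{r'}_\tau$.
- $\|\partial_hX\|_{L^r_\tau H^{1+2e}}\lesssim L^{2e-2/r}\|h\|$.

Hölder's inequality bounds all moments of $\sup_h\|\langle x\rangle^{-1}\partial_h\Theta\|_{H^{\delta'}}$ by $CL^{2\delta'-1}\le CL^{3\delta-\alpha}$. Applying $\chi\theta(D)$ and $\mathcal T$ finishes the proof. ∎

## 3. Non-homogeneous estimates

This section is deterministic. Define
$$\mathcal DG(s)=i\int_s^\infty e^{i(s-s')\Delta}G(s')\,ds',\qquad\mathcal L_Uw=s^{d-2}\big(2(|U|^2-\rho)w+(U^2-\tilde\rho)\bar w\big).$$
Thus $\mathcal L_U$ is the differential of $\mathcal N$ at $U$. The Leibniz rule and (2.4) give
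$$\int_{I_\sigma}\|\mathcal L_Uw\|_{H^m}\,ds\lesssim\big([U]_\sigma^2+\sigma^\beta\big)\sup_{I_\sigma}|w|_s,\tag{3.1}$$
$$\int_{I_\sigma}\|(\mathcal L_U-\mathcal L_{U'})w\|_{H^m}\,ds\lesssim\big([U]_\sigma+[U']_\sigma\big)[U-U']_\sigma\sup_{I_\sigma}|w|_s.\tag{3.2}$$

Assume that (2.4) holds with constant $K$. We call $\mathcal L$ *admissible* if it is an average of operators $\mathcal L_U$ with $[U-Z]_\sigma\le K\sigma^{-g}$ for all $\sigma$. For admissible $\mathcal L$, the factor in (3.1) is $O(\sigma^{-g})$ in the subcritical case. In the critical case it is only $O(\sigma^{2\beta})$.

For the rest of this section we are in the critical case. For $s\in I_\sigma$ and $Q\le\sigma^{1/2}$, define
$$\mathcal L^Qw=4s^{d-2}Z\,\Pi\operatorname{Re}(\bar Zw).$$
This operator also satisfies (3.1), with the factor $\sigma^{2\beta}$ and with $\|w\|_{L^2}$ in place of $|w|_s$. We assume that, for all such $\sigma,Q$ and all intervals $I\subset I_\sigma$,
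$$\Big\|\int_Ie^{-is\Delta}(\mathcal L_Z-\mathcal L^Q)e^{is\Delta}\,ds\Big\|_{H^m\to H^m}\le K\sigma^{2\beta}Q^{-1/16}.\tag{3.3}$$
This is verified in Section 4. Writing $w$ by Duhamel's formula, we deduce
$$\Big\|\int_Ie^{-is\Delta}(\mathcal L_Z-\mathcal L^Q)w\,ds\Big\|_{H^m}\lesssim\sigma^{2\beta}Q^{-1/16}\|w\|_{W_\sigma},\tag{3.4}$$
where
$$\|w\|_{W_\sigma}=\|w\|_{L^\infty(I_\sigma;H^m)}+\|(i\partial_s+\Delta)w\|_{L^1(I_\sigma;H^m)}.$$
All constants in this section depend polynomially on $K$.

**Proposition 3.1.** *Let $\mathcal L_1,\mathcal L_2,\mathcal L_3$ be admissible and let $1\le s_0\le s_1\le s_2\le s_3$. For $s\in[s_0,s_j]$ put*
$$T_jw(s)=i\int_s^{s_j}e^{i(s-s')\Delta}\mathcal L_jw\,ds'.$$
*Then*
$$\|T_1T_2T_3w(s_0)\|_{H^m}\lesssim s_0^{-g}s_3^{6\beta}\sup_{[s_0,s_3]}|w|_s.$$

The gain comes from the following cancellation.

**Lemma 3.2.** *Let $h,W\in L^2$ be real, with Fourier supports in $|\eta|\le q$ and $|\eta|\le q'$. If $|s-s'|qq'\lesssim1$, then*
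$$\Big|\operatorname{Re}\int h\,\overline{Z(s)}\;ie^{i(s-s')\Delta}\big(WZ(s')\big)\,dy\Big|\lesssim|s-s'|qq'\,\|Z(s)\|_\infty\|Z(s')\|_\infty\|h\|_2\|W\|_2.$$

*Proof.* Let $\tau=s-s'$ and $W_\tau=e^{i\tau\Delta}We^{-i\tau\Delta}$. The operators $h$ and $W_\tau$ are self-adjoint. Hence the left side equals $\frac12|\langle[h,W_\tau]Z(s),Z(s)\rangle|$.

The relation $(e^{i\eta'\cdot y})_\tau\,e^{i\eta\cdot y}=e^{-2i\tau\eta\cdot\eta'}e^{i\eta\cdot y}(e^{i\eta'\cdot y})_\tau$ gives
$$[W_\tau,h]=\sum_{|\nu|\ge1}\frac{(2i\tau)^{|\nu|}}{\nu!}\,\partial^\nu h\,(\partial^\nu W)_\tau.$$
For each term,
$$\big\langle\partial^\nu h\,(\partial^\nu W)_\tau Z(s),Z(s)\big\rangle=\big\langle e^{i\tau\Delta}(\partial^\nu W\,Z(s')),\,\partial^\nu h\,Z(s)\big\rangle.$$
Its modulus is at most $(qq')^{|\nu|}\|Z(s)\|_\infty\|Z(s')\|_\infty\|h\|_2\|W\|_2$. Summing over $\nu$ proves the lemma. ∎

*Proof of Proposition 3.1.* Normalize $\sup|w|_s=1$, and set $w_3=T_3w$ and $w_2=T_2w_3$. By (3.1), on their intervals of definition, $\|w_3\|_{W_\sigma}\lesssim s_3^{2\beta}$ and $\|w_2\|_{W_\sigma}\lesssim s_3^{4\beta}$.

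We use the same $Q\approx s_0^{1/4}$ on every block. First replace $\mathcal L_1$ by $\mathcal L^Q$ in $T_1w_2$. Then replace $\mathcal L_2$ by $\mathcal L^Q$ in $w_2$. By (3.2) and (3.4), the total error is
$$O\big((s_0^{-g}+s_0^{-1/64})s_3^{6\beta}\big).$$

In the remaining term, the inner operator produces $Z(s')W(s')$ with $W(s')$ real. The outer operator begins by applying $\Pi\operatorname{Re}(\overline{Z(s)}\,\cdot)$. For $s\in I_\sigma$ and $s\le s'\in I_{\sigma'}$ we have
$$|s-s'|\,\frac Q\sigma\,\frac Q{\sigma'}\le\frac{2Q^2}\sigma\lesssim s_0^{-1/2}.$$
By Lemma 3.2 and duality, this term is $O(s_0^{-1/2}s_3^{6\beta})$. ∎

## 4. The multilinear estimates

Both results of this section concern the critical case.

**Proposition 4.1.** *The bound (3.3) holds with $K\prec1$.*

We use the iterated noncommutative Khintchine inequality [HP], combined with Gaussian decoupling [dlPG]. Let $g_i$ be independent standard Gaussians, $B_{ij}$ Hilbert–Schmidt operators, and $2\le p<\infty$. Then the $L^p(\Omega;\mathfrak S_p)$ norm of $\sum(g_ig_j-\delta_{ij})B_{ij}$ is at most $C_p$ times the largest Schatten $\mathfrak S_p$ norm of four block operators. These are the row and the column formed by all the $B_{ij}$, and the matrices $[B_{ij}]$ and $[B_{ji}]$.

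*Proof.* **Step 1: reductions.** We have $\mathcal L_Z-\mathcal L^Q=s^{d-2}(2R_1+R_2)$, where, with $Z'=Z''=Z$,
$$\begin{aligned}R_1w&=\big(Z'\overline{Z''}-\mathbb E[Z'\overline{Z''}]\big)w-Z'\,\Pi(\overline{Z''}w),\\R_2w&=\big(Z'Z''-\mathbb E[Z'Z'']\big)\bar w-Z'\,\Pi(Z''\bar w)-Z''\,\Pi(Z'\bar w).\end{aligned}$$
By the Leibniz rule, it suffices to bound these on $L^2$ when $Z',Z''$ are derivatives of $Z$. We make four reductions.

- We replace $Z$ by $Z^{\rm mid}$. By (2.5), this costs $\sigma^{\beta+2\epsilon}Q^{-1/16}$.
- We take $I$ to have integer endpoints. This costs $\sigma^{\beta+2\epsilon-1}$.
- We restrict the input and output frequencies to $|\eta|\le\sigma^4$. For the complement, use the decay in (2.4) where $|y|\ge\sigma^2$. Where $|y|\le\sigma^2$, use the local smoothing bound
$$\int_{\mathbb R}\int_{|y|\le R}|e^{is\Delta}1_{|D|>\Lambda}\psi|^2\lesssim R\Lambda^{-1}\|\psi\|_2^2,$$
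which follows from [CFU, Lemma 2.5]. The cost is $O(\sigma^{-1/2})$.
- We subtract the expectations of the terms containing $\Pi$. By Cauchy–Schwarz and the variance bound in the proof of Lemma 2.2, this costs $\sigma^\beta Q^{3/8}(Q/\sigma)^d$.

What remains is an operator-valued Gaussian chaos of order two, whose coefficients have total Hilbert–Schmidt norm $O(\sigma^C)$. We show that the four block operators have operator norm $O(\sigma^\beta Q^{-1/8})$. Their $\mathfrak S_p$ norms are then $O(\sigma^{\beta+C/p}Q^{-1/8})$. Taking $p$ large and summing over $I,Q,\sigma$ proves the proposition.

**Step 2: the block operators.** Denote the frequencies of the three factors by $\eta_1,\eta_2,\eta_3$, the second factor being the conjugated one. The output frequency is $\eta_0=\eta_1-\eta_2+\eta_3$. Put
$$b_1=\eta_1-\eta_2=\eta_0-\eta_3,\qquad b_3=\eta_3-\eta_2=\eta_0-\eta_1,\qquad q=Q/\sigma.$$
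The resonance function is $-2b_1\cdot b_3$, so the time integral is $O(\sigma^{d-1}\langle\sigma b_1\cdot b_3\rangle^{-1})$. The two operators carry the following multipliers $\mathbf c$:

- in $R_1$, the Gaussian frequencies are $(\eta',\eta'')=(\eta_1,\eta_2)$, and $\mathbf c=1_{|b_3|>q}$;
- in $R_2$, they are $(\eta',\eta'')=(\eta_1,\eta_3)$, and $\mathbf c=1_{|b_1|,|b_3|>q}-1_{|b_1|,|b_3|\le q}$.

By (2.6), we can factor out $\sigma^{d-1}(\sigma^{-\alpha}Q^{3/16})^2=\sigma^\beta Q^{3/8}$. This leaves a kernel on $\{\eta_0=\eta_1-\eta_2+\eta_3\}$ bounded by
$$\mathcal K=|\mathbf c|\,\langle\eta'\rangle^{-d}\langle\eta''\rangle^{-d}\langle\sigma b_1\cdot b_3\rangle^{-1}.$$

Each block operator splits the four frequencies into two groups. It is therefore a direct integral over the signed sum of the frequencies in one group. On each fiber we use the Hilbert–Schmidt norm, whose square is at most $\iint\mathcal K^2\,d\eta'd\eta''$. There are two cases.

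*The fixed quantity is $\eta_0$, the frequency of $w$, or (for $R_1$ only) $\eta_1+\eta_3$.* Then $(b_1,b_3)$ is an invertible affine function of $(\eta',\eta'')$, with linear part independent of the fiber. The integral of $|b_1\cdot b_3|^{-1/2}$ over unit cubes is uniformly bounded. Hence $\iint\mathcal K^2\lesssim\sigma^{-1/2}\le Q^{-1}$.

*The fixed quantity is $b_3$, or (for $R_2$ only) $b_1$.* By symmetry, assume it is $b_3$. If $|b_3|>q$, integration in $\eta_1$ gives $\iint\mathcal K^2\lesssim(\sigma q)^{-1}=Q^{-1}$. If $|b_3|\le q$, then $\mathbf c=0$ unless $|b_1|\le q$, and so $\iint\mathcal K^2\lesssim q^d\le Q^{-1}$.

In every case the norm is $O(\sigma^\beta Q^{3/8}Q^{-1/2})$, as claimed. ∎

**Lemma 4.2.** *For intervals $I\subset I_\sigma$, we have $\|\int_Ie^{-is\Delta}\mathcal N(Z)\,ds\|_{H^m}\prec\sigma^{2\beta}$.*

*Proof.* In the original variables, this is a third-order Wiener integral with kernel
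$$\mathcal H=\int_Je^{-it\Delta}\big(p_{k_1}\otimes\bar p_{k_2}\otimes p_{k_3}\big)\,dt,\qquad J\subset\big[\tfrac1{2\sigma},\tfrac1\sigma\big],$$
where
$$p_k=e^{ik\cdot x-it|k|^2}\big(e^{it\Delta}a(\cdot,k)\big)(x-2tk).$$
Put $b_1=k_1-k_2$, $b_3=k_3-k_2$ and $D_0=|b_1|+|b_3|$. By Galilean invariance the integrand equals
$$e^{i(k_1-k_2+k_3)\cdot x}\,e^{2itb_1\cdot b_3}\,G(t,x).$$
Here $G$ is $e^{-it\Delta}$ applied to a product of three Schwartz functions, centered at $-2tb_3$, $-2t(b_1+b_3)$ and $-2tb_1$.

Hence $G$ and $\sigma^{-1}\partial_tG$ have size $O(\langle D_0/\sigma\rangle^{-M}\prod_j\langle k_j\rangle^{-\alpha})$ in $\langle x\rangle^{-m}L^2$, for every $M$. One integration by parts gives
$$\|\langle x\rangle^m\mathcal H\|_{L^2}^2\lesssim\frac{\langle D_0/\sigma\rangle^{-M}}{(\sigma+|b_1\cdot b_3|)^2}\prod_j\langle k_j\rangle^{-2\alpha}.$$

Recall that $2\alpha=d-1-\beta$. The integral of $\langle k\rangle^{-2\alpha}$ over any $(d-1)$-dimensional disc of radius $\sigma$ is therefore $O(\sigma^\beta)$. Slicing orthogonally to $b_1$, we find that the $k_3$ integral contributes $O(\sigma^{\beta-1}|b_1|^{-1}\langle b_1/\sigma\rangle^{-M/2})$.

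Next, $\langle\cdot\rangle^{-2\alpha}*\langle\cdot\rangle^{-2\alpha}\lesssim\langle\cdot\rangle^{2-d+2\beta}$. The variance is thus at most
$$C\sigma^{\beta-1}\int|b_1|^{1-d+2\beta}\langle b_1/\sigma\rangle^{-M/2}\,db_1\lesssim\sigma^{3\beta}.$$
Taking the supremum over $I$ and $\sigma$ costs an arbitrarily small power of $\sigma$. ∎

## 5. The deterministic fixed point

**Definition 5.1.** A Schwartz datum $F$, together with $Z,\rho,\tilde\rho$, is *controlled with constant $K$* if (2.4) holds with constant $K$ for $|\nu|\le m+2$, if (3.3) holds in the critical case, and if there is an approximate solution $U^{\rm a}=e^{is\Delta}(F+\mathcal Y(s))$ such that, for $s\ge1$, $\tau\ge0$ and $|\nu|\le m+2$,
$$|\partial^\nu e^{i\tau\Delta}F|+s^g|\partial^\nu e^{i\tau\Delta}\mathcal Y(s)|\le K(\langle\tau\rangle+|y|)^{-\alpha'},\tag{5.1}$$
$$[U^{\rm a}-Z]_\sigma\le K\sigma^{-g},\tag{5.2}$$
$$\big\|e^{is\Delta}F+\mathcal D\mathcal N(U^{\rm a})-U^{\rm a}\big\|_{H^m}\le Ks^{-7}.\tag{5.3}$$

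**Theorem 5.2 (Deterministic well-posedness).** *For each $K$ there is $s_0\ge1$ such that every datum controlled with constant $K$ generates a solution $U$ of (2.2) on $[0,\infty)$ with $U=e^{is\Delta}F+\mathcal D\mathcal N(U)$. It has the form*
$$U=U^{\rm a}+r\ \text{ on }[s_0,\infty),\qquad U=e^{is\Delta}\big(F+\mathcal Y(s_0)\big)+V\ \text{ on }[0,s_0],$$
*where $\|r(s)\|_{H^m}\le s^{-5}$ and $\|V(s)\|_{H^m}\lesssim_K1$.*

*Suppose that a sequence of data is controlled with the same $K$, and that the functions estimated in (2.4) and (5.1)–(5.3) are Cauchy in the corresponding weighted norms. Then $s^3r$ and $V$ are Cauchy in $L^\infty_sH^m$.*

*Proof.* **Step 1: large $s$.** Let $\mathcal X^A$ have the norm $\sup_{s\ge s_0}s^A\|r(s)\|_{H^m}$, and let $T=\mathcal D\mathcal L_{U^{\rm a}}$. We claim that, for $3\le A\le5$ and large $s_0$,
$$\|(1-T)^{-1}\|_{\mathcal X^{A+1}\to\mathcal X^A}\lesssim_K1.\tag{5.4}$$
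In the subcritical case this is immediate, since (3.1) gives $\|T\|_{\mathcal X^A\to\mathcal X^A}\lesssim s_0^{-g}$.

In the critical case, $T$ maps $\mathcal X^{A+2\beta}$ to $\mathcal X^A$. To estimate $T^3r(s)$, split $r$ at time $s^2$. Apply Proposition 3.1 to the earlier part and (3.1) to the later part. This gives
$$\|T^3r(s)\|_{H^m}\lesssim\big(s^{-g+12\beta-A}+s^{12\beta-2A}\big)\|r\|_{\mathcal X^A}.$$
So $T^3$ is small on $\mathcal X^A$, and $(1-T)^{-1}=(1-T^3)^{-1}(1+T+T^2)$ satisfies (5.4).

The equation for the remainder is
$$(1-T)r=e+\mathcal D\mathcal R(r).$$
Here $e\in\mathcal X^7$ is the function in (5.3), and $\mathcal R$ collects the terms quadratic and cubic in $r$. By (5.1), $U^{\rm a}$ is bounded in $W^{m,\infty}$. Since $d\le4$, it follows that $\|\mathcal R(r)\|_{H^m}\lesssim s^2\|r\|_{H^m}^2$ when $\|r\|_{H^m}\le1$, with the corresponding difference estimate.

On the unit ball of $\mathcal X^5$, the right side of the equation therefore has size and Lipschitz constant $O(s_0^{-1})$ in $\mathcal X^6$. The contraction principle gives $r$.

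For two data, subtract the equations and use (5.4) with $A=3$. By (3.2), the additional term $(T-T')r'$ is $o(1)s^{2\beta-5}$. This proves the Cauchy property of $s^3r$.

**Step 2: the energy estimate.** Put $\tilde Z=e^{is\Delta}(F+\mathcal Y(s_0))$, $U=\tilde Z+V$ and $V(s_0)=r(s_0)$. Since $\alpha'>\frac d4$, (5.1) bounds $\tilde Z$ in $W^{m+2,4}\cap W^{m+2,\infty}$. Likewise (2.4) bounds $\rho,\tilde\rho$ in $H^m\cap W^{m,\infty}$.

With $\mu=s^{d-2}$ and $G=-\mu(2\rho U+\tilde\rho\bar U)$, the equation is
$$(i\partial_s+\Delta)V=\mu|U|^2U+G.$$
It is locally well-posed in $H^m$. Define
$$\mathcal E=\|V\|_{H^1}^2+\tfrac\mu2\|U\|_{L^4}^4.$$
Differentiating gives
$$\begin{aligned}\mathcal E'={}&\tfrac{\mu'}2\|U\|_4^4+2\mu\operatorname{Re}\langle|U|^2U,i\Delta\tilde Z\rangle+2\operatorname{Re}\langle-\Delta V+\mu|U|^2U,-iG\rangle\\&-2\mu\operatorname{Im}\langle|U|^2U,\tilde Z\rangle+2\operatorname{Im}\langle G,V\rangle.\end{aligned}$$
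We have $\mu'\ge0$, $\|G\|_{H^1}\lesssim1+\|V\|_{H^1}$ and $\|G\|_4\lesssim\mu\|U\|_4$. Hence $-\mathcal E'\lesssim_K1+\mathcal E$. So $V$ stays bounded in $H^1$ as $s$ decreases from $s_0$.

**Step 3: continuation.** For $d=3$, the subcritical $H^1$ theory and persistence of regularity extend $V$ to $[0,s_0]$, with an $H^m$ bound depending only on $K$.

For $d=4$ we use the perturbation argument of [TVZ]. On an interval $[s_1-\ell,s_1]$, let $W$ solve
$$(i\partial_s+\Delta)W=\mu(s_1)|W|^2W,\qquad W(s_1)=V(s_1).$$
Ryckman and Visan [RV] proved that finite-energy solutions of (1.1) on $\mathbb R^4$ are global, with $L^6_{t,x}$ norm bounded in terms of the energy. Apply this to $\mu(s_1)^{1/2}W$. Strichartz estimates then bound $W$ in $\mathcal S=L^4_sW^{1,8/3}_y$ by a constant depending only on $K$.

Since $W^{1,8/3}\subset L^8$, triple products map $\mathcal S^3$ into the dual Strichartz space $L^{4/3}_sW^{1,8/5}_y$. Every term in the equation for $V-W$ that contains $\tilde Z$, $\rho$, $\tilde\rho$ or $\mu-\mu(s_1)$ gains a factor $\ell^{1/4}$, either in this space or in $L^1_sH^1$.

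Divide the interval into boundedly many pieces on which $\|W\|_{\mathcal S}$ is small. If $\ell\le\ell(K)$, a continuity argument on each piece bounds $V$ in $\mathcal S$. By Step 2 this can be repeated until $s=0$. Persistence of regularity then gives the $H^m$ bound.

In both dimensions, Gronwall's inequality in $H^m$ gives the Cauchy property of $V$. ∎

## 6. Probabilistic estimates

Define the multilinear expansion by $U_0=Z$, $Y_0=0$ and
$$Y_{n+1}=\mathcal D\mathcal N(U_n),\qquad U_{n+1}=e^{is\Delta}F+Y_{n+1},\qquad\mathcal Y_n=e^{-is\Delta}Y_n.$$
In the original variables these are Picard iterates for Schwartz data, so they are well defined. They are odd polynomials in $\xi$ and real polynomials in $\pi$. Put $D_n=U_{n+1}-U_n$. Then
$$D_{n+1}=\mathcal D\mathcal L_{(n)}D_n,\qquad\mathcal L_{(n)}=\int_0^1\mathcal L_{U_n+\lambda D_n}\,d\lambda.\tag{6.1}$$

**Theorem 6.1.** *For a suitable $n$, the datum (1.5) is controlled with $U^{\rm a}=U_n$ and $K\prec1$. Moreover, $[Y_n]_\sigma\prec\sigma^{-g}$.*

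The next lemma converts bounds on derivatives in the noise into pointwise bounds. Let $\pi^{x_0}$ be the parameter obtained by translating $a$ and $\chi$ by $x_0$. Let $\mathsf U_{x_0}$ be the unitary operator on $L^2(\Omega)$ that translates the noise. Translation covariance of the original equation shows that $G=\mathcal Y_n(s)$ satisfies
$$e^{-iy\cdot x_0/2}G[\pi]=\mathsf U_{x_0}G[\pi^{x_0}].\tag{6.2}$$

**Lemma 6.2.** *Let $G[\pi]$ be an odd polynomial in $\xi$ and a polynomial in $\pi$, of bounded degrees, satisfying (6.2). Let $0<\gamma<\frac d2$. Suppose that, for all $m$, all $L$ and all deterministic $\psi$,*
$$\Big\|\sup_{h\in\mathsf H_L,\ \|h\|\le1}|\langle\partial_hG,\psi\rangle|\Big\|_{L^2(\Omega)}\lesssim\Lambda L^{-\gamma}\|\psi\|_{H^{-m}}.$$
*Then all moments of $\partial^\nu e^{i\tau\Delta}G(y)$ are $O(\Lambda(\langle\tau\rangle+|y|)^{-\gamma})$.*

*Proof.* Let $\mathcal F_L$ be generated by the noise at frequencies $|k|\le L$, with $\mathcal F_{1/2}$ trivial. Set
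$$G_L=\mathbb E[G\mid\mathcal F_L]-\mathbb E[G\mid\mathcal F_{L/2}].$$
Since $G$ is odd, $G=\sum_LG_L$. The Gaussian Poincaré inequality in the variables of $\mathsf H_L$ gives
$$\|\langle G_L,\psi\rangle\|_{L^2(\Omega)}\lesssim\Lambda L^{-\gamma}\|\psi\|_{H^{-m}}.$$

The map $\pi\mapsto G_L[\pi]$ is a polynomial, and this bound is uniform on bounded sets. By polarization, it also holds for every derivative of $x_0\mapsto G_L[\pi^{x_0}]$ at $x_0=0$.

Now $G_L$ satisfies (6.2). On $\mathcal F_L$-measurable polynomials of bounded degree, the generators of $\mathsf U_{x_0}$ have norm $O(L)$. Differentiating (6.2) in $x_0$ therefore shows that each factor of $y$ costs $O(L)$. Consequently, for all even $M$,
$$\|\langle G_L,\psi\rangle\|_{L^2(\Omega)}\lesssim\Lambda L^{-\gamma}\|\langle y/L\rangle^{-M}\psi\|_{H^{-M}}.$$
Take $\psi=e^{-i\tau\Delta}\partial^\nu\delta_y$. By Lemma 2.1 and duality, the last norm is $O(\omega_L(\tau,y))$. Summing over $L$ with Lemma 2.1 completes the proof. ∎

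*Proof of Theorem 6.1.* The bounds on $F$, $Z$, $\rho$, $\tilde\rho$ and the estimate (3.3) were proved in Sections 2 and 4. The function in (5.3) is $D_n$. It remains to estimate $\mathcal Y_n$ and $D_n$. Each induction below is carried out for all $m$ simultaneously.

**The subcritical case.** Here $F_3=0$. We show by induction that, for unit vectors $h\in\mathsf H_L$,
$$\|\partial_hD_n(s)\|_{H^m}\prec s^{-(n+1)g}L^{-\alpha},\qquad|\partial^\nu e^{i(\tau-s)\Delta}D_n(s)|\prec s^{-(n+1)g}(\langle\tau\rangle+|y|)^{-\alpha'}.$$
The second bound implies $[D_n]_\sigma\prec\sigma^{\beta/2+\epsilon-(n+1)g}$. We have $\partial_hD_0=\mathcal D\mathcal L_Z\partial_hZ$ and
$$\partial_hD_{n+1}=\mathcal D\mathcal L_{U_{n+1}}\partial_hD_n+\mathcal D(\mathcal L_{U_{n+1}}-\mathcal L_{U_n})\partial_hU_n.$$
By (2.3), (3.1) and (3.2), each step gains $s^{\beta+2\epsilon}=s^{-8g/5}$ in the first bound, which is more than required. Lemma 6.2 then gives the second bound.

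In particular, $|D_n|_s\prec s^{1-(n+1)g}$. For large $n$, (6.1) and (3.1) yield (5.3). The other bounds follow by summing the $D_j$.

**The critical case, Step 1: pointwise bounds.** Let $g_n=\frac1{40}-5n\delta$. We prove, for $1\le n\le5000$, that
$$|\partial^\nu e^{i\tau\Delta}\mathcal Y_n(s)|\prec s^{2\beta-g_{n-1}}(\langle\tau\rangle+|y|)^{-\alpha'}.\tag{6.3}$$
Taking $\tau=s$ and using Lemma 2.3, we see that (6.3) implies
$$[Y_n]_\sigma+[U_n-Z]_\sigma\prec\sigma^{-g_n}.\tag{6.4}$$
Since $g_n\ge2g$, this gives (5.1) and (5.2).

Assume (6.4) for all indices up to $n$; it is trivial for $n=0$. Fix a unit vector $h\in\mathsf H_L$ and put $w_j=\partial_hU_j$. Then $w_0=e^{is\Delta}\partial_hF_1$ and
$$w_{j+1}=e^{is\Delta}\partial_hF+\mathcal D\mathcal L_{U_j}w_j.$$

We first claim that, for $j\le n$ and uniformly in $G$,
$$\|\mathcal D\mathcal L_{U_j}e^{is\Delta}G\|_{H^m}\prec s^{2\beta-\delta/4}\|\langle y\rangle^\delta G\|_{H^m}.\tag{6.5}$$
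On $I_\sigma$ take $Q\approx\sigma^{1/2}$. By (3.2) and (3.3), replacing $\mathcal L_{U_j}$ by $\mathcal L^Q$ costs $O(\sigma^{-g})$. Next, split $G$ with a smooth cutoff $\varphi(y/\sigma^{1/4})$.

- The outer part has $L^2$ norm $O(\sigma^{-\delta/4})\|\langle y\rangle^\delta G\|_{L^2}$.
- For the inner part, apply Lemma 2.2 with $B=e^{is\Delta}\varphi(y/\sigma^{1/4})\langle D\rangle^{-d}$. This gives a contribution $O(\sigma^{-g})$.

Summing over blocks proves (6.5).

Since $\beta\ll\delta$, (6.5) and (3.1) show by induction that $w_j$ differs from its free part by $\prec s^{2j\beta-\delta/4}\Gamma_L$ in $H^m$. Therefore
$$\sup_{s\ge1}\|w_n\|_{H^m}\prec\Gamma_L,\qquad\|w_n\|_{W_\sigma}\prec\sigma^{2\beta}\Gamma_L.\tag{6.6}$$

Now test
$$\partial_h\mathcal Y_{n+1}(s)=i\int_s^\infty e^{-is'\Delta}\mathcal L_{U_n}w_n\,ds'$$
against a deterministic unit vector $\psi\in H^{-m}$. On $I_\sigma$, with $Q\approx\sigma^{1/2}$, there are three contributions.

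- The term $\mathcal L_{U_n}-\mathcal L_Z$ contributes $\sigma^{\beta-g_n}\Gamma_L$, by (3.2).
- The term $\mathcal L_Z-\mathcal L^Q$ contributes $\sigma^{4\beta-1/32}\Gamma_L$, by (3.4) and (6.6).
- For $\mathcal L^Q$, write $\psi=\sum_{|\nu|\le m}\partial^\nu\psi_\nu$ with $\|\psi_\nu\|_2\lesssim1$, and let $W=\Pi\operatorname{Re}(\bar Zw_n)$. The integrand is a sum of terms
$$s'^{\,d-2}\big\langle\partial^{\nu_1}W,\ \Pi(\overline{\partial^{\nu_2}Z}\,e^{is'\Delta}\psi_\nu)\big\rangle.$$
By Lemma 2.2 with $B$ of rank one, these contribute $\sigma^{2\beta-1/32}\Gamma_L$.

Each of these bounds holds up to a random factor that is independent of $h$ and has bounded moments. Sum over the blocks and use Lemma 2.3. This verifies the hypothesis of Lemma 6.2 with $\Lambda=s^{\beta-g_n}$ and $\gamma=\alpha-3\delta$. Hence (6.3) holds for $n+1$.

**Step 2: the error.** By (6.4), the operators $\mathcal L_{(n)}$ are admissible. Since $2\alpha'+2>d$ and $\frac d2-\alpha'<1$, (6.3) gives the tail estimate
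$$|e^{i(s-s')\Delta}Y_n(s')|_s\prec s\,(s')^{-g},\qquad1\le s\le s'.\tag{6.7}$$

Let $B=1000$, so that $Bg=10$. Given $s$, put $s_j=s^{B^j}$. We have $D_0=e^{is\Delta}F_3+Y_1$. Use Lemma 4.2 on $[s,s_1]$ and (6.7) for the part beyond $s_1$. This gives
$$|D_0|_s\prec s^{2B\beta}.$$

Next, apply (6.1) three times, cutting the successive integrals at $s_1$, $s_2$ and $s_3$. By (6.7), the tail beyond $s_{j+1}$ is $O(s_j^{-9})$ at all times up to $s_j$. The outer integrals enlarge it by at most $s_j^{4\beta}$. Proposition 3.1 therefore gives
$$|D_{n+3}|_s\prec s^{-g+6B^3\beta}\sup_{s\le s'\le s_3}|D_n|_{s'}+s^{-8}.$$

For small $\beta$, induction yields $|D_{3j}|_s\prec s^{-jg/2}$ for $1\le j\le1600$. In particular, $|D_{4800}|_s\prec s^{-8}$. One more application of (6.1) and (3.1) gives $\|D_{4801}(s)\|_{H^m}\prec s^{-7}$, which is (5.3). ∎

## 7. Conclusion – Proof of main theorems

*Proof of Theorem 1.1.* Let $a_N=a\theta_N$. The sequences $a_N$ and $N^\kappa(a_{2N}-a_N)$ are bounded in $\mathcal A^\alpha$.

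Each quantity in Definition 5.1 is the norm of a Banach-valued polynomial $P(\pi)$. Apply Theorem 6.1 along the segment
$$a_N+\lambda N^\kappa(a_{2N}-a_N),\qquad0\le\lambda\le1.$$
A polynomial of fixed degree that is bounded on $[0,1]$ has bounded coefficients. Evaluating at $\lambda=N^{-\kappa}$, we obtain
$$\mathbb E\|P(a_{2N})-P(a_N)\|\lesssim N^{-\kappa}.\tag{7.1}$$
This is summable over dyadic $N$. So, almost surely, the data $\mathfrak f_N$ are controlled with a common constant and satisfy the Cauchy hypothesis of Theorem 5.2. This holds for every $m$.

Undo the transform (2.1). For each $N$, Theorem 5.2 gives a solution on $[0,\infty)$ that is continuous in $L^2$, locally bounded in time with values in $L^\infty$, and has datum $\mathfrak f_N$. By Gronwall's inequality in $L^2$ and the $L^\infty$ continuation criterion, it is the classical solution $u_N$.

For $S<\alpha'-\frac d2$, the space $\langle y\rangle^{-S}L^2$ contains both $H^m$ and the function $\langle y\rangle^{-\alpha'}$. By Theorem 5.2 and (5.1) with $\tau=0$, the profiles $e^{-is\Delta}U(s)$ therefore converge in this space, uniformly in $s$. Applying $\mathcal T^{-1}$ gives convergence of $u_N$ in $L^\infty([0,\infty);H^S)$. Since $\alpha'$ can be taken arbitrarily close to $\alpha_0$, this proves the convergence in (1). The argument for (7.1) also compares two choices of cutoffs, so the limit does not depend on them.

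The transformed solutions and the counterterms converge in $W^{m,\infty}$, locally uniformly in $s\in[0,\infty)$. This proves (2), including the decay bound.

Finally, the equation for $V$ gives
$$\|e^{-is\Delta}V(s)-V(0)\|_{H^m}\lesssim s^{d-1}.$$
This is (3), with $u_+=\mathcal T^{-1}(F+\mathcal Y(s_0)+V(0))$.

For negative times, apply the result to $\overline{u(-t)}$. Its datum has the symbol $\overline{a(x,-k)}$, which belongs to $\mathcal A^{\alpha_0}$. ∎

*Proof of Theorem 1.2.* The part $\chi\theta_N(D)(X-\lambda\Theta)$ of the datum has the form (1.5), with $\alpha_0=1$. Its parameters $\pi_N$ are bounded, and so are $N^\kappa(\pi_{2N}-\pi_N)$. It remains to add $\zeta_N=\chi\theta_N(D)\zeta$, which may depend on the noise in an arbitrary way.

**Step 1: uniform bounds for shifts.** Choose $\chi_1\in C_c^\infty$ equal to $1$ on the support of $\chi$, and let $a'=\chi_1(x)\langle k\rangle^{-\alpha}\in\mathcal A^\alpha$. Then
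$$\zeta_N=a'(x,D)h_N,\qquad h_N=\langle D\rangle^\alpha\zeta_N.$$
Since $\alpha<1$, (1.4) shows that $h_N$ converges in $L^2$ almost surely.

For $h\in L^2$, let $Z_h=e^{is\Delta}\mathcal Ta'(x,D)h$. Consider the expansion for the datum $f+a'(x,D)h$, started from $U_0=Z+Z_h$, with $\rho$ and $\tilde\rho$ unchanged. Let $P(h)$ be any of the functions estimated in (5.1), in (5.3), or in the bound $[Y_n]_\sigma\prec\sigma^{-g}$, with its weighted norm. We claim that, for each $R$,
$$\sup_{\|h\|_{L^2}\le R}\|P(h)\|\prec1.\tag{7.2}$$

By approximation, we may assume that $a'$ has compact support in $k$. Let $\xi'$ be an independent complex white noise. Apply Theorem 6.1 to the datum $f+\lambda'a'(x,D)\xi'$, $0\le\lambda'\le1$, Wick ordering with respect to its full Gaussian part. The resulting function is a polynomial $\sum_j\lambda'^jP_j$, and its coefficients satisfy $\|P_j\|\prec1$.

Each factor of $\xi'$ carries one power of $\lambda'$. Each new counterterm carries two powers of $\lambda'$ and no factor of $\xi'$. Hence $P_j$ has degree at most $j$ in $\xi'$, and its part of degree exactly $j$ contains no new counterterm. That part, evaluated at $h$, is the $j$-homogeneous term of $P(h)$.

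Regard $\xi'$ as a standard Gaussian over the real Hilbert space $L^2(\mathbb R^3;\mathbb C)$. Gaussian integration by parts then gives
$$P(h)=\sum_j\frac1{j!}\,\mathbb E_{\xi'}\big[P_j\,{:}\xi'(h)^j{:}\big].$$
Consequently
$$\|P(h)\|\le\sum_j\|h\|_{L^2}^j\big(\mathbb E_{\xi'}\|P_j\|^2\big)^{1/2},$$
which proves (7.2).

**Step 2: the shift is small.** To obtain (5.2) we need $[Z_h]_\sigma\lesssim\sigma^{-g}\|h\|_{L^2}$. Strichartz and Sobolev inequalities give
$$\|e^{it\Delta}v\|_{L^3_tL^\infty_x}\lesssim\|v\|_{H^\alpha},$$
because $\alpha>\frac56$. Apply this to $v=x^\nu a'(x,D)h$, and use Hölder's inequality on $[\frac1{2\sigma},\frac1\sigma]$. After the transform, we obtain
$$\Big(\int_{I_\sigma}s\,\|\partial^\nu Z_h\|_\infty^2\,ds\Big)^{1/2}\lesssim\sigma^{-1/6}\|h\|_{L^2}.$$
With the additional weight $\langle y/s\rangle^{3/4}$, the same expression is $O(\sigma^\beta\|h\|_{L^2})$, by (2.3) and Lemma 2.1. Interpolation gives
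$$[Z_h]_\sigma\lesssim\sigma^{\beta-1/18}\|h\|_{L^2}.$$
Since $U_n-Z=Z_h+e^{is\Delta}F_3+Y_n$, (5.2) follows.

**Step 3: convergence.** The argument for (7.1) applies to $\pi_N$, uniformly over $\|h\|_{L^2}\le R$. Moreover $P$ is a polynomial in $h$, so (7.2) makes it Lipschitz on bounded sets.

Almost surely, the full data $\chi\theta_N(D)\phi$ are therefore controlled with a common constant and satisfy the Cauchy hypothesis of Theorem 5.2. The rest of the proof of Theorem 1.1 applies without change. ∎
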